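# Every nonconstant analytic shear flow is unstable in the energy norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonconstant real-analytic shear flow of the two-dimensional Euler equations, in a periodic channel or on a torus, is Lyapunov unstable in the $L^2$ norm of the velocity. The solutions are smooth and unforced. No spectral assumption is made, so Arnold-stable flows are included. The result follows from a construction of solutions that undergo nonlinear inviscid damping to a prescribed shear flow, with a prescribed scattering profile of any size. The shear flow need not be monotone.

## 1. Introduction

Let $M=\mathbb T\times I$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $I$ is either $[0,L]$ or $\mathbb R/L\mathbb Z$. Consider the Euler equations
$$\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u_2|_{\partial M}=0. \tag{1.1}$$
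Write $\omega=\partial_xu_2-\partial_yu_1$. Every shear flow $U=(b(y),0)$ is a steady solution, with vorticity $-b'$.

Arnold [1] proved that many shear flows are stable under perturbations of small enstrophy. Shnirelman [14] considered perturbations that are small only in energy. He proved that every nonconstant parallel flow in a periodic channel can be changed by a fixed amount by an arbitrarily small *external force*. This leaves the question of stability in Lyapunov's sense.

> Is a nonconstant shear flow unstable in $L^2$ under perturbations of the initial velocity alone?

### Previous results

To my knowledge, the answer was known for smooth solutions in two situations.

* If the linearized operator has an unstable eigenvalue, nonlinear instability in $L^2$ is due to Grenier [6] and Lin [10].
* Nonlinear inviscid damping was proved near Couette flow by Bedrossian and Masmoudi [2], and near a class of strictly monotone flows by Ionescu and Jia [8] and Masmoudi and Zhao [11]. Reversing time shows that the limits of their nonstationary solutions are unstable in $L^2$. These limits are monotone and are determined by the data.

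For non-monotone flows there is a linear damping theory [15], but the recent paper [16] records nonlinear damping as open. Guo and Luo [7] obtain local relaxation in an infinite channel through escape of vorticity to infinity, which cannot happen on $M$. The instability theorems of Koch [9] and of Drivas, Elgindi and Jeong [5] concern norms stronger than the enstrophy norm.

### New results

Fix $\gamma=1.001$. A family of functions is *Gevrey-bounded* if
$$\|\partial^\alpha F\|_\infty\le C^{|\alpha|+1}|\alpha|!^\gamma$$
for all $\alpha$, with one constant $C$. A single such function is called *Gevrey*.

Call $b$ *admissible* if it is Gevrey and, at each point of $I$, some derivative $b^{(n)}$ with $n\ge1$ is nonzero. Every nonconstant real-analytic function on $I$ is admissible.

**Theorem 1.** *Let $b$ be admissible and let $k_0$ be a sufficiently large integer, depending only on $b$. Let $S$ be a compact subset of the interior of $I$ on which $b'\neq0$. Let $a(x,y)$ be a real Gevrey function that is supported in $\mathbb T\times S$, is $2\pi/k_0$-periodic in $x$, and has zero mean in $x$.*

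*Then (1.1) has a global smooth solution such that, for all $m$ and all $t\ge1$,*
$$\|\omega(t,x+tb(y),y)+b'(y)-a(x,y)\|_{C^m}\le C_m/t,$$
$$\|u(t)-U\|_{L^\infty}\le C/t,\qquad \|\nabla u(t)\|_{L^\infty}\le C.$$
*Moreover, $t\|u(t)-U\|_{L^2}\to\|\partial_x^{-1}a/b'\|_{L^2}$ as $t\to\infty$.*

**Theorem 2.** *Every admissible shear flow is Lyapunov unstable in $L^2$. More precisely, for each $\eta>0$ there is $\varepsilon_0>0$ with the following property. For all $\delta>0$ and $0\le s<1$, some smooth solution of (1.1) satisfies*
$$\|u(0)-U\|_{C^s}<\delta,\qquad \|\omega(0)+b'\|_{L^\infty}<\eta,\qquad \sup_{t>0}\|u(t)-U\|_{L^2}\ge\varepsilon_0 .$$

Constant flows are stable, by conservation of energy and momentum. Thus **an analytic shear flow is stable in the energy norm if and only if it is constant.** The range $s<1$ is sharp, because Poiseuille flow is stable in the enstrophy norm [1].

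Theorem 1 applies in particular to the Poiseuille and Kolmogorov flows. It appears to give the first nonstationary solutions that damp to a non-monotone shear flow. If $a\ne0$, then $\omega(t)\to-b'$ weakly but not strongly in $L^2$.

We do not claim that all small perturbations damp. Profiles of lower regularity, or with flat critical points, are not covered.

### Method

Our interpolation step resembles an argument of Meyries [12]. He derives nonlinear instability from essential spectrum, without a spectral gap, for equations whose nonlinearity loses derivatives. His argument closes by estimating the error twice, sharply in a weak norm and crudely in a strong norm. He then interpolates so near the weak end that the crude bound does no harm [12, Lemma 6.3].

Here the growth comes from the continuous spectrum, through Orr's mechanism [13]. An expansion in $1/t$ gives an approximate solution with error $e^{-t^{0.999}}$. This is not enough, since the energy estimate allows errors to grow like $e^{Ct}$.

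On the time window $[T^{0.99},T]$ we therefore introduce a strong norm. It counts about $T^{1.1}$ derivatives along a vector field nearly tangent to the vorticity filaments. In this norm we prove only the crude growth bound $e^{CT}$. Interpolation then reduces the growth in $L^2$ to $e^{T^{0.9}}$. This lets us improve the error to $e^{-t^{1.005}}$, which does beat the energy estimate.

We borrow three ideas: solving from $t=\infty$, as Caglioti and Maffei did for Landau damping [3]; regularity along transported directions, from Chemin [4]; and high-order correctors, from Grenier [6]. The numerical exponents are not optimized.

## 2. An approximate solution

Write $\|\cdot\|$ for the $L^2$ norm and $\langle f\rangle$ for the average in $x$. Put
$$f^{\ne}=f-\langle f\rangle,\qquad \nabla^\perp=(-\partial_y,\partial_x),\qquad \{f,g\}=f_xg_y-f_yg_x,$$
$$D=\partial_t+b\partial_x,\qquad \sigma=0.999 .$$
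Note that $\sigma\gamma<1$. All functions on $M$ below are $2\pi/k_0$-periodic in $x$.

Let $\mathbb P$ be the orthogonal projection onto the fields $\nabla^\perp\psi$ with $\psi\in H^1(M)$ and $\psi|_{\partial M}=0$. For $u\in U+\operatorname{Ran}\mathbb P$, the field $u\cdot\nabla u$ has mean zero. Hence (1.1) is equivalent to
$$\mathcal R(u):=\partial_tu+\mathbb P(u\cdot\nabla u)=0 .$$
The curl of $\mathcal R(U+\nabla^\perp\psi)$ is
$$\mathcal E(\psi)=D\Delta\psi-b''\psi_x+\{\psi,\Delta\psi\}.$$
Integration by parts in $x$ gives
$$\langle\mathcal E(\psi)\rangle=\partial_y^2\big(\partial_t\langle\psi\rangle+\langle\psi_x\psi_y\rangle\big). \tag{2.1}$$

Set $z=x-tb(y)$. In the coordinates $(t,z,y)$, the operator $D$ becomes $\partial_t$ and the bracket is unchanged. The derivative $\partial_y$ becomes $\partial_y-tb'\partial_z$, and $\Delta$ becomes
$$\Delta_t=t^2b'^2\partial_z^2-t(2b'\partial_y+b'')\partial_z+\partial_z^2+\partial_y^2 .$$

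**Lemma 3.** *For large $t$ there are Gevrey-bounded families $\Phi(t,z,y)$ and $G(t,z,y)$, smooth in $t$ and supported in $\mathbb T\times S$, such that*
$$\bar\psi=t^{-2}\Phi(t,x-tb,y),\qquad \bar u=U+\nabla^\perp\bar\psi,\qquad g=e^{-t^\sigma}G(t,x-tb,y)$$
*satisfy $\mathcal R(\bar u)=\mathbb Pg$. Moreover, $\Phi^{\ne}=(b'\partial_z)^{-2}a+O(1/t)$ in every $C^m$.*

**Proof.** *Formal series.* Try $\psi=\sum_{n\ge0}t^{-n-2}\phi_n(z,y)$. Then $\Delta_t\psi=\sum t^{-n}w_n$, where
$$w_n=b'^2\partial_z^2\phi_n-(2b'\partial_y+b'')\partial_z\phi_{n-1}+(\partial_z^2+\partial_y^2)\phi_{n-2}. \tag{2.2}$$
Terms with a negative index are zero. By (2.1), the equation $\mathcal E(\psi)=0$ holds formally if
$$n\,w_n^{\ne}=\Big(-b''\partial_z\phi_{n-1}+\sum_{i+j=n-1}\{\phi_i,w_j\}\Big)^{\ne}, \tag{2.3}$$
$$(n+2)\langle\phi_n\rangle=\sum_{i+j=n-1}\langle\partial_z\phi_i\,\partial_y\phi_j\rangle-b'\sum_{i+j=n}\langle\partial_z\phi_i\,\partial_z\phi_j\rangle . \tag{2.4}$$
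Take $w_0=a$, and for $n\ge1$ let (2.3) define $w_n^{\ne}$. Then (2.2) gives $\phi_n^{\ne}$ and $\langle w_n\rangle$, and (2.4) gives $\langle\phi_n\rangle$. All these functions are supported in $\mathbb T\times S$.

*Bounds.* Put
$$|f|_n=\sup_\alpha\frac{\|\partial^\alpha f\|_{L^\infty(\mathbb T\times S)}}{B^{|\alpha|}(|\alpha|+n)!^\gamma}.$$
Here $B$ is so large that $a$, $b'$, $b''$ and $1/b'$ have finite norm $|\cdot|_0$. For first-order derivatives $\partial,\partial'$,
$$|f|_{n+1}+|\partial f|_{n+1}\le C|f|_n,\qquad |fh|_{i+j}+|\partial f\,\partial'h|_{i+j+1}\le C|f|_i|h|_j .$$
To check the product bounds, take $m$ derivatives, of which $l$ fall on the first factor. Put $p=l+i$ and $q=m-l+j$. Since $\binom ml\le\binom{p+q}p$, the normalized contribution of these terms is at most
$$C\binom{p+q}{p}^{1-\gamma}(1+\min(p,q))^\gamma .$$
The sum over $l$ is bounded, because $\binom{p+q}p\ge2^{\min(p,q)}$.

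Let $A_n=|w_n|_n+|\phi_n|_n+|\partial_z\phi_n|_n$. Estimating the unknowns in the order in which they were defined gives, for $n\ge1$,
$$A_n\le C\Big(A_{n-1}+A_{n-2}+\sum_{i+j=n-1}A_iA_j+\sum_{i=1}^{n-1}A_iA_{n-i}\Big).$$
The terms of (2.4) containing $\partial_z\phi_0\,\partial_z\phi_n$ are handled by the bound already obtained for $\phi_n^{\ne}$. The series $\sum_{n\ge1}A_ns^n$ is therefore majorized by the solution of
$$y=C\big[(s+s^2)(A_0+y)+s(A_0+y)^2+y^2\big],\qquad y(0)=0 .$$
This solution is analytic near $s=0$ by the implicit function theorem. So $A_n\le C^{n+1}$, and for some $C_1$ the family $\phi_n/(C_1^nn!^\gamma)$ is Gevrey-bounded.

*Summation.* Choose a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$\Phi=\sum_n\chi(nt^{-\sigma})\,t^{-n}\phi_n .$$
Since $\sigma\gamma<1$, there is $c>0$ such that $C_1^nn!^\gamma t^{-n}\le t^{-cn}$ for $n\le2t^\sigma$ and large $t$. Thus $\Phi$ is Gevrey-bounded. Treating the terms with $n\le1/c$ separately, we also get $\Phi=\phi_0+O(1/t)$.

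Expand $\mathcal E(\bar\psi)$ into terms linear and bilinear in the $\phi_i$. The terms carrying $t^{-n-1}$ with $n\le t^\sigma$ involve only indices $i\le n$. They do not see the cutoff, so they cancel. There remain $O(t^2)$ terms, each of total index at least $t^\sigma-3$. Each is $t^{C-ct^\sigma}$ times a member of a Gevrey-bounded family. Hence $e^{t^\sigma}\mathcal E(\bar\psi)$ is Gevrey-bounded in $(z,y)$.

Finally, put
$$g_1=-\partial_y\big(\partial_t\langle\bar\psi\rangle+\langle\bar\psi_x\bar\psi_y\rangle\big),\qquad g_2=\partial_x^{-1}\mathcal E(\bar\psi)^{\ne}.$$
By (2.1), $g_1$ is a primitive of $-\langle\mathcal E(\bar\psi)\rangle$, and it is supported in $S$. So $g$ has the required bounds and $\operatorname{curl}g=\mathcal E(\bar\psi)$. ∎

## 3. A linear estimate at the shear flow

Write $\Delta_k=\partial_y^2-k^2$ and $V_c=b''/(b-c)$. Functions on $I$ satisfy Dirichlet or periodic boundary conditions.

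The next lemma determines $k_0$. Its proof is a compactness argument in the spirit of the limiting absorption principle of [15], but it allows degenerate critical points.

**Lemma 4.** *There are $k_0$ and $C$ such that, for all $|k|\ge k_0$, $c\in\mathbb C\setminus\mathbb R$ and $\phi\in H^2(I)$,*
$$|k|\,\|\phi'\|+k^2\|\phi\|\le C\|(\Delta_k-V_c)\phi\| .$$

**Proof.** Otherwise there are sequences $k\to\infty$, $c$ and $\phi$ with
$$\|(\Delta_k-V_c)\phi\|=o(kE^{1/2}),\qquad E=\|\phi'\|^2+k^2\|\phi\|^2 .$$
We pass to subsequences freely. Testing with $\overline\phi$ shows that $V_c$ cannot stay bounded, so $c$ converges to a value of $b$. After subtracting a constant and conjugating, we may assume $c\to0$ and $\operatorname{Im}c>0$.

The function $b$ has finitely many zeros. For each zero $y_i$ of order $n_i\ge2$, put $\ell_i=|c|^{1/n_i}$. Define
$$H=\sum_i\int\frac{|\phi|^2}{|y-y_i|^2+\ell_i^2}\,dy,$$
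and normalize so that $E+H=1$. Then
$$\|\phi\|\le1/k,\qquad \|\phi\|_\infty\to0,\qquad E+\int V_c|\phi|^2=o(1).$$
We reach a contradiction by proving
$$\operatorname{Re}\int V_c|\phi|^2\ge H-o(1). \tag{3.1}$$
We split the integral with a partition of unity.

*Away from the zeros,* $V_c$ is bounded and the contribution is $o(1)$.

*Near a simple zero,* $V_c=(b''/b')\,\partial_y\log(b-c)$, and the logarithm is bounded in $L^2$. Integration by parts bounds the contribution by $C\|\phi\|_\infty\|\phi\|_{H^1}=o(1)$.

*Near a multiple zero,* say $y_i=0$, we have $b=\beta y^n(1+O(y))$ with $\beta\ne0$. Rescale:
$$F(s)=\ell^{-1/2}\phi(\ell s),\qquad W(s)=\ell^2V_c(\ell s).$$
The normalization gives
$$\int\Big(|F'|^2+(k\ell)^2|F|^2+\frac{|F|^2}{1+s^2}\Big)ds\le1 .$$
So $F\rightharpoonup F_\infty$ in $H^1_{\rm loc}$. The limit is defined on $\mathbb R$, or on a half-line with $F_\infty(0)=0$.

We claim that $F_\infty=0$. This is clear if $k\ell\to\infty$. In any case we may assume $c/|c|\to\nu$. With $B(s)=\beta s^n$,
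$$W\to W_\infty=\frac{B''}{B-\nu-i0}\quad\text{strongly in }H^{-1}_{\rm loc}.$$
Indeed, the real roots of $B=\nu$ are simple. Near them the logarithmic formula above applies, and the logarithms converge in $L^2$.

Now suppose $k\ell\to\kappa<\infty$. The rescaled right-hand side is $o(k\ell)$ in $L^2$, so
$$-F_\infty''+\kappa^2F_\infty+W_\infty F_\infty=0 .$$
We may test with $\overline{F_\infty}$, since $W_\infty=O(s^{-2})$ at infinity and $F_\infty/(1+|s|)\in L^2$. This gives
$$\int\big(|F_\infty'|^2+\kappa^2|F_\infty|^2\big)+\int W_\infty|F_\infty|^2=0. \tag{3.2}$$
Note that $BB''>0$ for $s\ne0$. There are three cases.

1. *$\nu$ is not real.* Multiply (3.2) by $\nu$ and take imaginary parts:
$$\int\Big(|F_\infty'|^2+\kappa^2|F_\infty|^2+\frac{BB''}{|B-\nu|^2}|F_\infty|^2\Big)=0 .$$
Hence $F_\infty=0$.

2. *$\nu$ is real and $B=\nu$ has no root in the domain.* Then $B-\nu$ has the sign of $B$, so $W_\infty>0$ for $s\neq0$. Again $F_\infty=0$.

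3. *$\nu$ is real and there are roots.* The imaginary part of (3.2) is $\pi\sum B''|F_\infty|^2/|B'|$, summed over the roots. All terms have the sign of $\nu$, so $F_\infty$ vanishes at each root $s_0$. Hence $W_\infty F_\infty\in L^1_{\rm loc}$ and $F_\infty\in C^1$.

   On the unbounded interval beyond $s_0$ we have $W_\infty>0$. Testing on that interval gives $F_\infty=0$ there, so $F_\infty(s_0)=F_\infty'(s_0)=0$. Since $|F_\infty''|\le C|F_\infty|/|s-s_0|$ near $s_0$, Gronwall's inequality gives $F_\infty=0$ near $s_0$. Uniqueness for the ODE then gives $F_\infty=0$ everywhere.

This proves the claim. Consequently, for fixed $A$, a smooth cutoff to $|y|\le2A\ell$ contributes $o(1)$ to both sides of (3.1).

Choose $A$ large and $y_*$ small. For $A\ell\le|y|\le y_*$,
$$\operatorname{Re}V_c=\frac{b''}{b}\operatorname{Re}\frac1{1-c/b}\ge\frac{n(n-1)}{2y^2}\ge\frac1{y^2}.$$
The region $|y|\ge y_*/2$ contributes $O(k^{-2})$ to the term of $H$ belonging to this zero. This proves (3.1). ∎

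From now on $k_0$ is at least as large as in Lemma 4. On an interval $[T_0,T]$, put
$$\|f\|_{L^2_\mu}^2=\int_{T_0}^Te^{2\mu t}\|f(t)\|^2\,dt .$$

**Lemma 5.** *Let $\psi$ and $h$ be smooth in space, and zero on $\partial M$ (of mean zero, on the torus). Suppose that*
$$D\Delta\psi-b''\psi_x=\Delta h,\qquad \psi(T)=0 .$$
*Then $\|\psi\|_{L^2_\mu}\le C\mu^{-3}\|h\|_{L^2_\mu}$ for $0<\mu\le1$. The constant is independent of $\mu$, $T_0$ and $T$.*

**Proof.** Expand in a Fourier series in $x$. The zero mode satisfies $\partial_t\psi_0=h_0$, and Young's inequality gives the bound with $\mu^{-1}$. All other modes have $|k|\ge k_0$.

For nonreal $c$, the operator $\Delta_k-V_c$ is Fredholm of index zero. It is injective by Lemma 4, hence invertible. So the bounded operator $b-b''\Delta_k^{-1}$ on $L^2(I)$ has real spectrum, and solutions of the homogeneous equation for the mode $k$ grow subexponentially.

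Extend $h_k$ by zero outside $[T_0,T]$. Extend $\psi_k$ by zero for $t>T$, and as a solution for $t<T_0$. We can then take the Fourier transform in time of $e^{\mu t}\psi_k$. With $\operatorname{Re}\lambda=-\mu$ and $c=i\lambda/k$, we get
$$(\lambda+ikb)(\Delta_k-V_c)\hat\psi=\Delta_k\hat h .$$

Given $f\in L^2(I)$, solve $(\Delta_k-V_c)\phi=f$. Lemma 4 and the bound $\|V_c\|_\infty\le C|k|/\mu$ give
$$|k|\|\phi'\|+k^2\|\phi\|\le C\|f\|,\qquad \|\phi''\|\le C\mu^{-1}\|f\| .$$
For $j\le2$, the $j$-th derivative of $(\lambda+ikb)^{-1}$ is bounded by $C|k|^j\mu^{-j-1}$. Therefore
$$\Big|\int\hat\psi f\Big|=\Big|\int\hat h\,\Delta_k\frac{\phi}{\lambda+ikb}\Big|\le C\mu^{-3}\|\hat h\|\,\|f\| .$$
Duality and Plancherel's theorem finish the proof. ∎

## 4. The two-norm estimate

In this section $T$ is large, and
$$T_0=T^{0.99}\le t\le T,\qquad N=\lceil T^{1.1}\rceil,\qquad \rho(t)=T^{-0.1}(t/T)^2 .$$
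Thus $T^{-0.12}\le\rho\le T^{-0.1}$. Constants do not depend on $t$, $T$ or the number of derivatives. The symbol $o(1)$ refers to $T\to\infty$.

### 4.1 The strong norm

Choose a Gevrey cutoff $\theta(y)$ with $0\le\theta\le1$ and $\theta=1$ near $S$. Take it compactly supported in the interior of $I$ and in $\{b'\ne0\}$. Define
$$q=\frac{\theta}{t\theta+T(1-\theta)},\qquad \zeta=\frac{Tq}{b'},\qquad Z=T\partial_x+\zeta\partial_y .$$
Then $0\le q\le1/t$ and $\partial_tq=-q^2$. It follows that
$$[Z,D]=qZ. \tag{4.1}$$
The field $Z$ is tangent to $\partial M$ and commutes with $\partial_x$. Near $\mathbb T\times S$, in the coordinates $(z,y)$, it equals $\frac{T}{tb'}\partial_y$. So it does not differentiate the fast phase $z$.

Put $Z^\alpha=Z^{\alpha_1}\partial_x^{\alpha_2}$, and define the time-dependent norms
$$\|f\|_*=\sum_{|\alpha|\le N}\frac{\rho^{|\alpha|}}{\alpha!}\|Z^\alpha f\|,\qquad [f]=\sum_{|\alpha|\le N}\frac{\rho^{|\alpha|}}{\alpha!}\|Z^\alpha f\|_\infty .$$
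Leibniz's rule gives $\|fh\|_*\le[f]\,\|h\|_*$. We also use the derivatives $Y_1=t\partial_x$ and $Y_2=\partial_y$, with $Y^\beta=Y_1^{\beta_1}Y_2^{\beta_2}$.

**Lemma 6.**

*(a) We have $[q]\le(1+o(1))/t$ and $[\zeta]+\|\zeta_y\|_\infty\le CT^{0.03}$. The functions $e_j=(Z+\zeta_y)^j1$ satisfy*
$$\sum_{j=1}^N\frac{\rho^j}{j!}\|e_j\|_\infty=o(1).$$

*(b) Let $f=F(x-tb,y)$, with $F$ in a fixed Gevrey-bounded family. Suppose $F$ is supported in $\mathbb T\times S$ or is independent of $z$. Then $[Y^\beta f]\le CT^{3|\beta|}$ for $|\beta|\le T$.*

**Proof.** At a given point, the derivatives to be estimated depend only on the Taylor polynomials of degree $3N$ of $F$, $b'$, $\theta$ and $\theta/b'$. Replace these functions by those polynomials.

Put $r=T^{-0.02}$. Since $rN^{\gamma-1}\to0$, the polynomials and their gradients are bounded by $C$ on the complex polydisc of radius $3r$ about the point. On this polydisc
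$$|t\theta+T(1-\theta)|\ge t-CTr\ge t/2,$$
so $|q|\le C/t$ and $|\zeta|\le CT^{0.01}$ there.

Apply $n$ vector fields with coefficients bounded by $A$, shrinking the radius by $r/n$ each time. By Cauchy's estimate, this costs a factor at most $(CAn/r)^n$.

In the coordinates $(z,y)$, on the functions considered here,
$$Z=\zeta\partial_y,\qquad \partial_x=\partial_z,\qquad Y_1=t\partial_z,\qquad Y_2=\partial_y-tb'\partial_z .$$
So $Y^\beta$ costs at most $T^{3|\beta|}$, and $Z^\alpha$ costs at most $(CT^{0.03})^{|\alpha|}\alpha!$. Likewise, $e_{j+1}=(\zeta e_j)_y$ gives $|e_j|\le(CT^{0.03})^jj!$. Since $\rho T^{0.03}\to0$, summing geometric series proves the lemma. ∎

Let $u^\sharp=\bar u-U$. By Lemma 3,
$$u^\sharp=\big(t^{-1}b'\Phi_z-t^{-2}\Phi_y,\ t^{-2}\Phi_z\big).$$
Lemma 6 therefore gives
$$[\partial_y\bar u_1]\le C,\qquad [u^\sharp]+[\partial_x\bar u_1]+[\partial_y\bar u_2]\le C/t,\qquad [\partial_x\bar u_2]\le C/t^2. \tag{4.2}$$
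Moreover,
$$u^\sharp\cdot\nabla=p_1Z+p_2\partial_x,\qquad p_1=\frac{b'\Phi_z}{tT},\qquad p_2=-\frac{\Phi_y}{t^2},\qquad [p_i]\le \frac C{t^2}. \tag{4.3}$$

Put $\bar D=\partial_t+\bar u\cdot\nabla$. Let $\|\cdot\|_\bullet$ stand for either $\|\cdot\|$ or $\|\cdot\|_*$.

**Lemma 7.** *For smooth $f$:*

*(i) $\|\mathbb Pf\|_\bullet\le2\|f\|_\bullet$.*

*(ii) $[f]\le C\max_{|\beta|\le2}\|Y^\beta f\|_*$.*

*(iii) If $f(T)=0$, then $\|f(t)\|_\bullet\le\int_t^T\|\bar Df(s)\|_\bullet\,ds$.*

**Proof.** Only the starred norm needs an argument. Put $\tilde Z=Z+\zeta_y$. Then
$$\partial_yZ=\tilde Z\partial_y,\qquad \tilde Z^nf=\sum_{j=0}^n\binom nje_jZ^{n-j}f .$$
By Lemma 6(a),
$$\sum_{n+l\le N}\frac{\rho^{n+l}}{n!\,l!}\big\|(\tilde Z^n-Z^n)\partial_x^lf\big\|\le o(1)\|f\|_* . \tag{4.4}$$

(i) Write $\mathbb Pf=\nabla^\perp\psi$. The field $X=\nabla\psi-(f_2,-f_1)$ is divergence-free. Consider
$$A=\partial_x^l\big(Z^n\psi_x,\ \tilde Z^n\psi_y\big),\qquad B=\partial_x^l\big(\tilde Z^nX_1,\ Z^nX_2\big).$$
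The field $A$ is the gradient of $\partial_x^lZ^n\psi$, which vanishes on $\partial M$. The field $B$ is divergence-free. So $A\perp B$, and $\|A\|\le\|A-B\|$.

Sum with the weights, and use (4.4) to replace $\tilde Z$ by $Z$. This gives
$$\|\nabla\psi\|_*\le\|f\|_*+o(1)\big(\|\nabla\psi\|_*+\|f\|_*\big),$$
which proves (i).

(ii) Apply the inequality $\|h\|_\infty\le C(\|h\|+\|h_x\|+\|h_y\|+\|h_{xy}\|)$ to $h=Z^\alpha f$, and use (4.4).

(iii) By (4.1),
$$[Z^n,D]=\sum_{j=1}^n\binom nj(Z^{j-1}q)\,Z^{n-j+1}.$$
Let $Q=\sum_{|\alpha|\le N}|\alpha|\frac{\rho^{|\alpha|}}{\alpha!}\|Z^\alpha f\|$. The last identity, (4.3) and Leibniz's rule give
$$\sum_{|\alpha|\le N}\frac{\rho^{|\alpha|}}{\alpha!}\big\|[Z^\alpha,\bar D]f\big\|\le\Big([q]+\frac{[p_1]+[p_2]}{\rho}\Big)Q\le\frac{1+o(1)}t\,Q .$$
The field $\bar u$ is divergence-free and tangent to $\partial M$, and $\dot\rho/\rho=2/t$. Hence
$$-\frac d{dt}\|f\|_*\le\|\bar Df\|_*+\frac{1+o(1)}tQ-\frac2tQ\le\|\bar Df\|_* . \qquad∎$$

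### 4.2 The linearized equation

Consider the backward problem
$$\partial_tv+\mathbb P(\bar u\cdot\nabla v+v\cdot\nabla\bar u)=\mathbb Pf,\qquad v(T)=0. \tag{4.5}$$
The force $f$ may be complex. It is smooth in space and piecewise continuous in time. By standard linear theory there is a unique solution $v=\nabla^\perp\psi$, smooth in space. On the torus we take $\psi$ of mean zero.

Define
$$\mathcal N_m(f)=\sup_{T_0\le t\le T}\max_{|\beta|\le m}\|Y^\beta f\|,\qquad \mathcal N_m^*(f)=\sup_{T_0\le t\le T}\max_{|\beta|\le m}\|Y^\beta f\|_* .$$

**Proposition 8.** *For large $T$ and $0\le m\le T^{0.1}$,*
$$\mathcal N^*_m(v)\le e^{CT}\mathcal N^*_m(f),\qquad \mathcal N_m(v)\le e^{T^{0.9}}\mathcal N_m(f)+e^{-N}\mathcal N^*_m(f).$$

**Proof.** *Step 1: the crude bound in the strong norm.* We have
$$\bar u\cdot\nabla v-v\cdot\nabla\bar u=\nabla^\perp(\bar u\cdot\nabla\psi)\in\operatorname{Ran}\mathbb P .$$
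So (4.5) can be written as
$$\bar Dv=(1-2\mathbb P)(v\cdot\nabla\bar u)+\mathbb Pf .$$
Lemma 7, (4.2) and Gronwall's inequality give
$$\mathcal N_0^*(v)\le e^{CT}\mathcal N_0^*(f). \tag{4.6}$$

*Step 2: interpolation.* Fix $t$. Put $a_n=\|Z^n\psi\|$ and $K=T^{5/4}$. The adjoint of $Z$ is $-Z-\zeta_y$, so
$$a_n^2\le a_{n-1}\big(a_{n+1}+\|\zeta_y\|_\infty a_n\big).$$
Thus the ratio $a_{n+1}/a_n$ drops by at most $\|\zeta_y\|_\infty$ at each step. By Lemma 6, $N\|\zeta_y\|_\infty\le K$. So if $a_1>2Ka_0$, then $a_N\ge K^{N-1}a_1$. In all cases,
$$a_1\le2Ka_0+K^{1-N}a_N .$$

Now $Z\psi=Tv_2-\zeta v_1$, so $a_N\le CT(N/\rho)^{N-1}\|v\|_*$. Also $N/(K\rho)\le2T^{-0.03}$ and $|\zeta|/T\le C/t$. We obtain
$$\|v_2\|\le2T^{1/4}\|\psi\|+Ct^{-1}\|v\|+e^{-2N}\|v\|_* . \tag{4.7}$$

*Step 3: the fine bound in the weak norm.* Let $\mu=T^{-1/8}$. By (4.2), every entry of $\nabla\bar u$ except $\partial_y\bar u_1$ is $O(1/t)$. The energy identity for (4.5) therefore gives
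$$\|v(t)\|\le\int_t^T\Gamma(s)\,ds,\qquad \Gamma=C\big(\|v_2\|+t^{-1}\|v\|+\|f\|\big).$$
By Young's inequality, $\|v\|_{L^2_\mu}\le\mu^{-1}\|\Gamma\|_{L^2_\mu}$.

The curl of (4.5) is the equation of Lemma 5, with
$$\Delta h=\operatorname{curl}\big(f-u^\sharp\cdot\nabla v-v\cdot\nabla u^\sharp\big).$$
Let $\chi\in H^2$ vanish on $\partial M$. Both $u^\sharp$ and $v$ are divergence-free and tangent to $\partial M$. Two integrations by parts give
$$\int h\,\Delta\chi=-\int f\cdot\nabla^\perp\chi-\int v\cdot(u^\sharp\cdot\nabla)\nabla^\perp\chi-\int u^\sharp\cdot(v\cdot\nabla)\nabla^\perp\chi .$$
By duality and $H^2$ elliptic regularity, $\|h\|\le C(\|f\|+t^{-1}\|v\|)$. Lemma 5 yields
$$\|\psi\|_{L^2_\mu}\le C\mu^{-3}\big(\|f\|_{L^2_\mu}+T_0^{-1}\|v\|_{L^2_\mu}\big).$$

Insert this into (4.7):
$$\|\Gamma\|_{L^2_\mu}\le C\,\frac{T^{1/4}}{\mu^4T_0}\|\Gamma\|_{L^2_\mu}+T^Ce^{\mu T}\big(\mathcal N_0(f)+e^{-2N}\mathcal N^*_0(v)\big).$$
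The first coefficient is $CT^{-0.24}$, so that term can be absorbed. Using $\mathcal N_0(v)\le T^{1/2}\|\Gamma\|_{L^2_\mu}$ and (4.6), we get
$$\mathcal N_0(v)\le T^Ce^{T^{7/8}}\big(\mathcal N_0(f)+e^{CT-2N}\mathcal N_0^*(f)\big). \tag{4.8}$$

*Step 4: higher derivatives, in either norm.* Let $w=\operatorname{curl}v$, $\bar\omega=\operatorname{curl}\bar u$ and $W_j(t)=\max_{|\beta|=j}\|Y^\beta w\|_\bullet$. We have the identities
$$\partial_x^{j+1}v=\mathbb P(0,\partial_x^jw),\qquad \partial_yv_1=\partial_xv_2-w,\qquad \partial_yv_2=-\partial_xv_1 .$$
Together with Lemma 7(i), they give
$$\max_{|\beta|=j+1}\|Y^\beta v\|_\bullet\le T^{C(j+1)}W_j .$$

The vorticity satisfies
$$\bar Dw=-v\cdot\nabla\bar\omega+\operatorname{curl}f,\qquad \bar D=\partial_t+t^{-1}\bar u_1Y_1+\bar u_2Y_2 .$$
Commute with $Y^\beta$, where $|\beta|=j$. The commutator terms of order $j$ in $w$ have coefficients
$$\beta_1/t,\qquad \beta_i\,Y_i(t^{-1}\bar u_1),\qquad \beta_i\,Y_i\bar u_2 .$$
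By (4.2), these are $O(j/t)$ in the norm $[\,\cdot\,]$. All other terms contain at most $j$ derivatives of $v$ or $j+1$ derivatives of $f$. By Lemma 6(b), their coefficients total at most $T^{C(j+1)}$. Lemma 7(iii) gives
$$W_j(t)\le\int_t^T\frac{Cj}{s}W_j(s)\,ds+T^{C(j+1)}\big(\mathcal N_j^\bullet(v)+\mathcal N^\bullet_{j+1}(f)\big).$$

The Gronwall factor is at most $T^{Cj}$. By induction on $j$,
$$\mathcal N_m^\bullet(v)\le T^{Cm^2}\big(\mathcal N_0^\bullet(v)+\mathcal N_m^\bullet(f)\big).$$
Since $T^{Cm^2}\le e^{T^{1/4}}$, the proposition follows from (4.6) and (4.8). ∎

## 5. From the approximate solution to an exact one

**Proposition 9.** *There is a real field $V(t)\in\operatorname{Ran}\mathbb P$, defined for large $t$, smooth in space and Lipschitz in time, such that for every $m$,*
$$\|V(t)\|_{H^m}\le C_me^{-t^{0.98}},\qquad \|\mathcal R(\bar u+V)(t)\|_{H^m}\le C_me^{-t^{1.005}} .$$

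**Proof.** *Step 1: one window.* Let $\xi\in\mathbb C$ with $|\xi|\le e^{T^\sigma/4}$. Put $g_\xi=g$ for $t\le T/2$ and $g_\xi=\xi g$ for $t>T/2$. The parameter $\xi$ will be used to compare different windows.

Set
$$J=\lceil T^{0.03}\rceil,\qquad \epsilon=e^{-T^{0.98}},\qquad \Lambda=e^{T^{0.9}},\qquad m_j=3J-2j .$$
For $1\le j\le J$, let $v_j$ solve (4.5) with force
$$f_1=-g_\xi,\qquad f_j=-\sum_{i=1}^{j-1}v_i\cdot\nabla v_{j-i}\quad(j\ge2).$$
We claim that
$$\mathcal N_{m_j}(v_j)\le\epsilon^j\Lambda^{-2},\qquad \mathcal N^*_{m_j}(v_j)\le e^{(2j-1)T^{1.01}} . \tag{5.1}$$

For $t>T/2$ we have $|\xi|e^{-t^\sigma}\le e^{-T^\sigma/4}$. So Lemmas 3 and 6 give
$$\mathcal N^*_{3J}(f_1)\le T^{CJ}e^{-T_0^\sigma}.$$
Since $T_0^\sigma\ge T^{0.989}$, Proposition 8 proves (5.1) for $j=1$.

In either norm, Leibniz's rule with Sobolev's inequality or Lemma 7(ii) gives
$$\mathcal N_m^\bullet(v\cdot\nabla\tilde v)\le C2^m\,\mathcal N^\bullet_{m+2}(v)\,\mathcal N^\bullet_{m+2}(\tilde v).$$
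If (5.1) holds for all indices below $j$, it follows that
$$\mathcal N_{m_j}(f_j)\le C^J\epsilon^j\Lambda^{-4},\qquad \mathcal N_{m_j}^*(f_j)\le C^Je^{(2j-2)T^{1.01}} .$$
Proposition 8 gives the starred bound in (5.1), and also
$$\mathcal N_{m_j}(v_j)\le C^J\epsilon^j\Lambda^{-3}+e^{-N+2JT^{1.01}} .$$
This is at most $\epsilon^j\Lambda^{-2}$, because $N\ge T^{1.1}$ and $JT^{1.01}\le2T^{1.04}$. The claim is proved.

Put $V^T_\xi=\sum_{j\le J}v_j$. Its value $V^T$ at $\xi=1$ is real and satisfies
$$\mathcal R(\bar u+V^T)=\mathbb P\sum_{i,j\le J,\ i+j>J}v_i\cdot\nabla v_j .$$
Hence, for fixed $m$ and large $T$, on $[T_0,T]$ we have
$$\|V_\xi^T\|_{H^m}\le e^{-T^{0.98}},\qquad \|\mathcal R(\bar u+V^T)\|_{H^m}\le e^{-T}. \tag{5.2}$$

*Step 2: comparing windows.* The field $V^T_\xi(t)$ is a polynomial in $\xi$. By (5.2), it is bounded by $1$ in $H^m$ on the disc $|\xi|\le e^{T^\sigma/4}$. The Schwarz lemma gives
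$$\|V_1^T-V_0^T\|_{H^m}\le2e^{-T^\sigma/4}.$$

For $\xi=0$, all the $v_j$ vanish on $[T/2,T]$. By uniqueness, on $[T_0,T/2]$ the first $\lceil(T/2)^{0.03}\rceil$ of them are exactly the terms of $V^{T/2}$. By (5.1), the others sum to at most $e^{-T}$ in $H^m$. Therefore
$$\|V^T-V^{T/2}\|_{H^m}\le3e^{-T^\sigma/4}\qquad\text{on }[T^{0.99},T/2]. \tag{5.3}$$

*Step 3: gluing.* Put $t_n=2^{0.99n}$. For large $n$ we have $t_{n+1}\le2^{n-1}$. On $[t_n,t_{n+1}]$, with $T=2^n$, define
$$V=(1-\lambda(t))V^{T/2}+\lambda(t)V^T,$$
where $\lambda$ increases linearly from $0$ to $1$. The pieces match at the endpoints. With $d=V^T-V^{T/2}$,
$$\mathcal R(\bar u+V)=(1-\lambda)\mathcal R(\bar u+V^{T/2})+\lambda\mathcal R(\bar u+V^T)+\lambda'd-\lambda(1-\lambda)\mathbb P(d\cdot\nabla d).$$
By (5.2) and (5.3), this is $O(e^{-T^\sigma/4})$ in $H^m$.

On this interval $t\le2T^{0.99}$, so $T^\sigma\ge(t/2)^{1.009}$. This proves the bound on the residual. The bound on $V$ follows from (5.2). For each $m$, the finitely many windows in which $T$ is not yet large enough are absorbed into $C_m$. ∎

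**Proof of Theorem 1.** Put $\tilde u=\bar u+V$. Then $\|\nabla\tilde u\|_\infty\le C$, and each higher derivative of $\tilde u$ grows at most polynomially in $t$.

For large $\tau$, let $u^\tau$ be the global smooth Euler solution with $u^\tau(\tau)=\tilde u(\tau)$. The difference $d=u^\tau-\tilde u$ lies in $\operatorname{Ran}\mathbb P$, by conservation of momentum. Its curl satisfies
$$(\partial_t+u^\tau\cdot\nabla)\operatorname{curl}d=-d\cdot\nabla\operatorname{curl}\tilde u-\operatorname{curl}\mathcal R(\tilde u).$$

Put $h_{-1}=0$ and $h_0=\|d\|$. For $m\ge1$ put $h_m=\|\operatorname{curl}d\|_{H^{m-1}}$, which is equivalent to $\|d\|_{H^m}$. We use the velocity energy identity for $m=0$, and the vorticity equation with the standard Moser commutator estimate for $m\ge1$. As long as $\|\nabla d\|_\infty\le1$, they give
$$|h_m'|\le C_m\big(h_m+t^{C_m}h_{m-1}+e^{-t^{1.005}}\big).$$
For every $A>0$ and $t\ge1$,
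$$\int_t^\infty e^{A(s-t)}s^Ae^{-s^{1.005}}\,ds\le C_A\,t^Ae^{-t^{1.005}} .$$
Integrating backward from $h_m(\tau)=0$ and inducting on $m$, we obtain
$$\|d(t)\|_{H^m}\le C_m'\,t^{C_m'}e^{-t^{1.005}}, \tag{5.4}$$
with constants independent of $\tau$.

The case $m=3$ shows that $\|\nabla d\|_\infty\le1$ persists on $[t_*,\tau]$, for some $t_*$ independent of $\tau$. So (5.4) holds on that interval for every $m$.

Along a subsequence $\tau\to\infty$, the fields $u^\tau(t_*)$ converge in $C^\infty$. Let $u$ be the global smooth Euler solution with the limiting datum. By (5.4), continuous dependence and Proposition 9,
$$\|u(t)-\bar u(t)\|_{H^m}\le C_me^{-t^{0.98}}\qquad(t\ge t_*).$$

The change of variables $x=z+tb(y)$ costs only a power of $t$ in each $C^m$. So it suffices to verify the assertions for $\bar u$. By Lemma 3,
$$\Delta_t(t^{-2}\Phi)=a+O(1/t)\quad\text{in }C^m,$$
$$\bar u-U=t^{-1}\big(\partial_z^{-1}a/b',\,0\big)+O(t^{-2})\quad\text{in }L^\infty,$$
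and $\nabla\bar u$ is bounded. ∎

**Proof of Theorem 2.** Choose an interior interval on which $b'\ne0$, and a nonzero Gevrey function $a_0$ supported there with $\|a_0\|_\infty<\eta$. Let $u$ be the solution given by Theorem 1 for $a=a_0(y)\cos k_0x$.

Reflection combined with time reversal,
$$\check u(t,x,y)=(u_1,-u_2)(-t,-x,y),$$
preserves (1.1) and fixes $U$. By Theorem 1 and interpolation between $L^\infty$ and $W^{1,\infty}$, as $\tau\to+\infty$ we have
$$\|\check u(-\tau)-U\|_{C^s}\le C\tau^{s-1},\qquad \|\operatorname{curl}\check u(-\tau)+b'\|_\infty\to\|a_0\|_\infty<\eta .$$

Since $a\ne0$, the solution $\check u$ is not identically $U$. By uniqueness, $\varepsilon_0:=\|\check u(0)-U\|_{L^2}>0$. For large $\tau$, the solution $t\mapsto\check u(t-\tau)$ has all the required properties. ∎
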